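\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\an}{\mathrm{an}}

\begin{document}

\title{Wild Decomposition Groups and the Birational Anabelian Geometry of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{12E30, 12F10, 12J25, 14G22, 14H05}
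\keywords{local theory, valuations, birational anabelian geometry, wild ramification}

\begin{abstract}
Let $k$ be a field with a $p$-adic absolute value whose completion is not algebraically closed. We show that a function field in one variable over $k$ is determined by its absolute Galois group, viewed as an extension of $G_k$, and that every isomorphism between such extensions comes from the fields. No finiteness or discreteness condition is imposed on $k$, and $G_k$ may be procyclic. The proof also recovers a curve over an algebraically closed field of characteristic zero from the decomposition groups in its maximal pro-$p$ abelian Galois group.
\end{abstract}

\maketitle

\section{Introduction}

A reconstruction theorem in birational anabelian geometry usually has two halves. The {\bf local theory} finds decomposition groups of valuations inside a Galois group, and the {\bf global theory} rebuilds the field from these subgroups. The local theory is available for very general fields. It rests on rigid elements \cite{Ko03}, \cite{EP} and on commuting-liftable pairs \cite{BT02}, two methods which were unified by Topaz \cite{Top}. In transcendence degree at least two, the constant field need not contribute any arithmetic at all. This was shown over $\overline\F_p$ by Bogomolov--Tschinkel \cite{BT08} and Pop \cite{Pop12}, and over every algebraically closed field in the recent preprint \cite{OAI}.

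Curves behave differently. Over an algebraically closed field $k$ of characteristic zero, the absolute Galois group of every function field in one variable is free of rank $\#k$ \cite{Dou}. So the question is {\bf how much arithmetic} the constant field must have. The known answers ask for a good deal. The field is taken to be finitely generated \cite{Pop94}, sub-$p$-adic \cite{Mo99}, \cite{CP}, contained in a suitable discretely valued field \cite{Mo03}, \cite{Mur}, or Kummer-faithful \cite{Mo15}. The proofs use global arithmetic, $p$-adic Hodge theory, or the injectivity of Kummer maps.

In this paper we show that, for $p$-adic constant fields, {\bf a single non-trivial Galois automorphism suffices}. For instance, function fields of curves are anabelian over every algebraic extension of $\Q_p$ other than $\overline\Q_p$, and over every perfectoid field of characteristic zero which is not algebraically closed.

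\subsection{Overview}

Consider a valuation of residue characteristic $p$ and its decomposition group in the maximal pro-$p$ abelian Galois group. Commuting-liftable pairs see only the ``minimized'' part of this group \cite{Top}, which ignores the principal units. Our global theory is built on the principal units instead.

A $\Z_p$-cover of a curve, with finitely many branch points, has an associated differential form $\omega$. If $\omega$ vanishes to order $m$ at $x$, then the $n$-th layer of the cover splits on a disc around $x$ of radius roughly $p^{-n/(m+1)}$. This principle is due to Lepage \cite[\S2]{Lep}, who applied it to resolution of non-singularities and to tempered fundamental groups of punctured Tate curves; see also Mochizuki--Tsujimura \cite{MT}. It implies that the decomposition groups know the divisor of $\omega$. We combine it with the identity
\begin{equation}\label{eq:ratio}
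h=\frac{\dlog(h-1)}{\dlog(h-1)-\dlog h}
\end{equation}
to recover the principal divisors and their pencils. The fundamental theorem of projective geometry then gives the field, as in \cite{BT08} and \cite{Pop12}.

It remains to find these wild decomposition groups when the constant field has absolute Galois group $\Z_\ell$. If $\ell\neq p$, rigid elements do this, in the form of a theorem of Koenigsmann. If $\ell=p$, that theorem does not apply to them. We then adapt Neukirch's use of Brauer groups \cite{Neu}, with a local-global principle of Mehmeti \cite{Meh} in place of class field theory.

\subsection{Notation}

All fields have characteristic zero, residue fields excepted, and subgroups of profinite groups are closed. An absolute value is {\bf $p$-adic} if it is non-archimedean and $|p|=1/p$. Its decomposition group is the absolute Galois group of the completion. We call a field {\bf $p$-adically henselian} if it is henselian for such an absolute value. Its absolute Galois group is then torsion-free.

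A {\bf function field} $K|k$ is a finitely generated regular extension of transcendence degree one. We put $\Delta_K=G_{K\bar k}$, so that $G_K/\Delta_K=G_k$. If $k=\bar k$, then $\Pi^a_K$ denotes the maximal pro-$p$ abelian quotient of $G_K$. The inertia and decomposition groups of a valuation $v$ are written $I_v\le D_v$.

\subsection{Main Results of the Paper}

\begin{thm}\label{thm:main}
Let $K|k$ and $K'|k'$ be function fields, and let $\Phi:G_K\to G_{K'}$ be an isomorphism with $\Phi(\Delta_K)=\Delta_{K'}$. Suppose that $k$ has a $p$-adic absolute value whose decomposition group $D\le G_k$ is non-trivial, and that one of the following holds:
\begin{itemize}
\item[(a)] $D$ is not a pro-$p$ group.
\item[(b)] The image of $D$ in $G_{k'}$ lies in the decomposition group of a $p'$-adic absolute value, for some prime $p'$.
\end{itemize}
Then there is a unique field isomorphism $\iota:\bar K\to\bar K'$ such that $\Phi(\sigma)=\iota\sigma\iota^{-1}$ for all $\sigma\in G_K$. It maps $K$ onto $K'$ and $k$ onto $k'$.
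\end{thm}

In case (a) there is no hypothesis on $k'$. Condition (b) is automatic if $k'$ is $p'$-adically henselian. It is also automatic in Grothendieck's relative setting, where $k=k'$ and $\Phi$ is an isomorphism over $G_k$.\footnote{In that setting $\iota|_{\bar k}$ commutes with $G_k$. It need not be the identity, since $G_k$ may be abelian.} For henselian constant fields we thus get a complete answer to the question above.

\begin{thm}\label{thm:iff}
For a $p$-adically henselian field $k$, the following are equivalent:
\begin{enumerate}
\item $k$ is not algebraically closed.
\item For all function fields $K|k$ and $K'|k$, every isomorphism $G_K\to G_{K'}$ over $G_k$ is induced by a field isomorphism $\bar K\to\bar K'$.
\item Function fields over $k$ whose absolute Galois groups are isomorphic over $G_k$ are isomorphic as fields.
\end{enumerate}
\end{thm}

The global theory itself needs no Galois action on the constants, and only an abelian Galois group. It applies to $\overline\Q$ and $\C$, since every field of characteristic zero has a $p$-adic absolute value.

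\begin{thm}\label{thm:abelian}
Let $K|k$ and $K'|k'$ be function fields over algebraically closed fields with $p$-adic absolute values. Let $\Phi:\Pi^a_K\to\Pi^a_{K'}$ be an isomorphism which matches the decomposition groups of closed points on the two sides, and also those of the prolongations of the absolute values. Then there is a unique field isomorphism $\iota:K\to K'$ with $\Phi(D_x)=D_{\iota x}$ for all closed points $x$.
\end{thm}

Reconstruction from abelian inertia in higher dimension was studied by Pop \cite{Pop18}, and a different enrichment of the Galois group of a curve by L\"udtke \cite{Lud}. We do not treat positive characteristic or the Hom-form. Theorem~\ref{thm:main} also leaves open the constant fields whose $p$-adic completions are all algebraically closed.

\subsection{A Guide Through the Paper}

\begin{itemize}
\item In \S\ref{sec:global} the constants are algebraically closed. We attach differential forms to characters and prove Theorem~\ref{thm:abelian}.
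\item In \S\ref{sec:local} we detect the required decomposition groups inside $G_K$ and prove Theorem~\ref{thm:main}.
\item In \S\ref{sec:appl} we deduce Theorem~\ref{thm:iff} and some further consequences.
\end{itemize}

\section{Wild Decomposition Groups}\label{sec:global}

In this section $k$ is algebraically closed with a $p$-adic absolute value and completion $C$. Let $X$ be the smooth projective model of $K|k$, and $X^{\an}$ the Berkovich space of $X_C$, which is compact \cite{Ber}. The points $b\in X^{\an}\smallsetminus X(k)$ are the prolongations $|\cdot|_b$ of the absolute value to $K$. We write $K_b$ for the completion, and we take $I_b\le D_b$ inside $\Pi^a_K$.

\subsection{Discs}

A {\bf disc at} $x\in X(k)$ is an affinoid neighbourhood $B$ of $x$, together with a function $t\in K$ which vanishes at $x$ and maps $B$ isomorphically onto the closed unit disc. Every point of $X(C)$ has a basis of neighbourhoods consisting of discs, because $k$ is dense in $C$. For $b\in B$ put
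\[ d(b)=|t|_b,\qquad \rho(b)=\inf_{a\in k}|t-a|_b,\qquad \|h\,dt\|_b=\rho(b)\,|h|_b . \]
The {\bf radius} $\rho(b)$ vanishes exactly on $X(C)$. If $b\in X(C)\smallsetminus X(k)$, then $K_b=C$ and $D_b=1$.

\begin{lem}\label{lem:dlog}
Let $b\in B$ have positive radius, and let $F$ be the inertia field of a prolongation of $b$ to $\bar K$. Then $\|\dlog g\|_b\le1$ for all $g\in F^\times$.
\end{lem}

\begin{proof}
By Weierstrass preparation, $g\in K^\times$ is a product of a unit on $B$ and of factors $(t-a)^{\pm1}$. The bound holds for each factor, hence on $K^\times$.

If $b$ has type 3 or 4, its residue field is algebraically closed. Then $F\subset K_b$, and the bound extends by continuity. If $b$ has type 2, choose $c\in k$ with $|c|=\rho(b)$. The derivation $c\,d/dt$ preserves the valuation ring of $K$, hence also its strict henselization $\Oc_F$, which is ind-\'etale over it. Since $F^\times=k^\times\Oc_F^\times$, the bound follows.
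\end{proof}

\subsection{Characters and Differential Forms}

Fix an isomorphism $\Z_p(1)\cong\Z_p$. Kummer theory identifies $\Hom(\Pi^a_K,\Z_p)$ with $\widehat K=\varprojlim K^\times/p^n$. For $x\in X(k)$, the group $I_x=D_x$ is generated by $\ord_x:\widehat K\to\Z_p$. Let $H_K$ be the module of those $f\in\widehat K$ whose {\bf support} $\{x:\ord_xf\ne0\}$ is finite. Throughout, $f_n\in K^\times$ denotes a representative of $f$ modulo $p^n$.

The next map is the Hodge--Tate map, cf.\ \cite{Col}. We give a direct construction.

\begin{lem}\label{lem:omega}
There is a $\Z_p$-linear map $f\mapsto\omega_f$ from $H_K$ to the rational differentials on $X_C$ such that
\begin{equation}\label{eq:approx}
\|\omega_f-\dlog f_n\|_b\le p^{-n}
\end{equation}
at every point $b$ of positive radius in every disc. The poles of $\omega_f$ are simple and lie in $X(k)$, and its residue at $x$ is $\ord_xf$. For $f\in K^\times$ one has $\omega_f=\dlog f$.
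\end{lem}

\begin{proof}
Fix a non-zero rational differential $\eta$ on $X$, and write $\dlog f_n=h_n\eta$. By Lemma~\ref{lem:dlog}, the sequence $(h_n)$ converges in each $K_b$. Its limit does not depend on the representatives and satisfies \eqref{eq:approx}. We must show that all these limits are one rational function.

Write $\dv f_n=A_n+p^nE_n$ with $A_n$ supported in the support of $f$. By Riemann--Roch, we may choose $f_n$ so that the support of $E_n$ has size bounded independently of $n$. Then the $h_n$ have bounded degree. By Riemann--Roch again, there is a finite-dimensional $C$-subspace $W\subset C(X)$ such that each $h_n$ is a quotient of two elements of $W$. If $(e_i)$ is a basis of $W$, the family $(e_i,\,e_ih_n)_i$ is therefore linearly dependent.

Let $\Sigma$ be a finite set of points $b$, and let $h$ be the limit of $(h_n)$ in $\prod_{b\in\Sigma}K_b$. Linear independence of a finite family in a normed space over the complete field $C$ is an open condition. So $(e_i,\,e_ih)_i$ is dependent, which means that $h\in C(X)$. This function is independent of $\Sigma$, since $C(X)$ embeds in each $K_b$. Put $\omega_f=h\eta$. Linearity and the last assertion follow from \eqref{eq:approx}.

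Now let $B$ be a disc at $x$ containing no point of the support of $f$, except possibly $x$. Such discs cover $X(C)$. After dividing $f_n$ by a $p^n$-th power in $k(t)$, we have
\begin{equation}\label{eq:unit}
f_n=t^{m_n}u_n,\qquad u_n\in\Oc(B)^\times,\quad u_n(x)=1,
\end{equation}
where $m_n\to\ord_xf$ in $\Z_p$. The forms $\dlog u_n$ converge in the Gauss norm of $B$. Hence $\omega_f-(\ord_xf)\,dt/t$ is holomorphic on $B$.
\end{proof}

For $Z\le\Pi^a_K$, define $\nu_Z(f)\in\Z_{\ge0}\cup\{\infty\}$ by $f(Z)=p^{\nu_Z(f)}\Z_p$. Suppose that $I_b\le Z$ and $\nu_Z(f)\ge n$. Then $f_n$ is a $p^n$-th power in the inertia field, so $\|\dlog f_n\|_b\le p^{-n}$ by Lemma~\ref{lem:dlog}. Thus
\begin{equation}\label{eq:upper}
\nu_Z(f)\le-\log_p\|\omega_f\|_b\qquad\text{whenever } I_b\le Z .
\end{equation}
The following is a variant of Lepage's computation of splitting radii \cite[\S2.2]{Lep}.

\begin{lem}\label{lem:radius}
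Let $B$ be a disc at $x$, let $f\in H_K$ satisfy $\ord_xf=0$, and put $m=\ord_x\omega_f$. For all $b$ of positive radius close enough to $x$, and all $Z$ with $I_b\le Z\le D_b$, one has
\[ \nu_Z(f)=-\log_p\rho(b)-m\log_pd(b)+O(1), \]
with a constant independent of $b$ and $Z$. If $\omega_f=0$, this means that $\nu_Z(f)=\infty$.
\end{lem}

\begin{proof}
Write $\rho=\rho(b)$ and $d=d(b)$. If $m<\infty$, then $\|\omega_f\|_b$ is a positive constant times $\rho d^m$ near $x$. So \eqref{eq:upper} gives the upper bound.

For the lower bound, shrink $B$ and take $f_n=u_n$ as in \eqref{eq:unit}. A unit $u$ on $B$ with $u(x)=1$ satisfies $|u-1|\le|t|$. On the disc $B_0=\{|t|\le p^{-2}\}$ we therefore have $|\log u|\le p^{-2}$ and $u=\exp\log u$. Since $u_{n+1}/u_n$ is the $p^n$-th power of such a unit, the functions $\log u_n$ converge on $B_0$ to a function $\varphi$, and
\[ |\log u_n-\varphi|\le p^{-n-2}. \]
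We have $d\varphi=\omega_f$ and $\varphi(x)=0$, so $\varphi=\sum_{i>m}c_it^i$.

For $b\in B_0$, choose $a\in k$ with $|t-a|_b\le\min(2\rho,d)$. Then $|t^i-a^i|_b\le2\rho d^{i-1}$. Hence $|\varphi-\varphi(a)|_b\le c\rho d^m$ for a constant $c$. If $c\rho d^m\le p^{-n-2}$, or if $\varphi=0$, then
\[ u_n=\exp(\varphi(a))\cdot\exp(\log u_n-\varphi(a)) \]
is a $p^n$-th power in $K_b$, hence in the henselization. In that case $\nu_Z(f)\ge\nu_{D_b}(f)\ge n$.
\end{proof}

\subsection{Main Results}

We will use the following remark several times:
\begin{equation}\label{eq:rigid}
\text{a non-constant function $h$ is determined by $\dv h$ and $\dv(h-1)$.}
\end{equation}
Indeed, $ch-1=c_1(h-1)$ forces $c=c_1=1$. Theorem~\ref{thm:abelian} is a special case of the next statement.

\begin{prop}\label{prop:global}
Let $K|k$ and $K'|k'$ be as in Theorem~\ref{thm:abelian}, with models $X$ and $X'$. Let $\Phi:\Pi^a_K\to\Pi^a_{K'}$ be an isomorphism such that:
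\begin{itemize}
\item[(i)] There is a bijection $x\mapsto x'$ from $X(k)$ to $X'(k')$ with $\Phi(I_x)=I_{x'}$.
\item[(ii)] For each $b\in X^{\an}$ of type 2 there are a subgroup $Z$ and a point $b'\in X'^{\an}\smallsetminus X'(k')$ with $I_b\le Z\le D_b$ and $I_{b'}\le\Phi(Z)\le D_{b'}$.
\end{itemize}
Then $x\mapsto x'$ is induced by a unique field isomorphism $K\to K'$.
\end{prop}

\begin{proof}
For $f\in\widehat K$ put $f'=f\circ\Phi^{-1}$. By (i), $\ord_{x'}f'$ is a unit multiple of $\ord_xf$. So $f\mapsto f'$ identifies $H_K$ with $H_{K'}$. It also identifies the submodules of characters with empty support, so $X$ and $X'$ have the same genus.

Fix a disc $(B,t)$ at a point $x$. Let $b_n$ be the Gauss point of $\{|t|\le p^{-n}\}$, and choose $Z_n$ and $b_n'$ as in (ii).

\smallskip\noindent\emph{Step 1: $b_n'\to x'$.}
By compactness, it suffices to show that no $y\neq x'$ is a cluster point. The approximation theorem gives $g\in K'$ with $\ord_{x'}g=1$ and $|g-1|_y<p^{-3}$. Write $g=f'$ with $f\in H_K$. Then $\ord_xf$ is a unit, so $\|\omega_f\|_{b_n}=1$ for large $n$. By \eqref{eq:upper} we get $\nu_{Z_n}(f)=0$. Thus $g$ is not a $p$-th power in the henselization at $b_n'$. Hence $b_n'$ lies outside the neighbourhood $\{|g-1|<p^{-3}\}$ of $y$.

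\smallskip\noindent\emph{Step 2: $\ord_x\omega_f=\ord_{x'}\omega_{f'}$ for all $f\in H_K$.}
If $\ord_xf\ne0$, both sides are $-1$. Otherwise call them $m(f)$ and $m'(f)$. For large $n$, the point $b_n'$ lies in a fixed disc at $x'$. It has positive radius because $Z_n\ne1$, and $\alpha_n=-\log_pd(b_n')$ tends to infinity.

Apply Lemma~\ref{lem:radius} on both curves to $\nu_{Z_n}(f)=\nu_{\Phi(Z_n)}(f')$. It shows that $m(f)$ is finite if and only if $m'(f)$ is. For $f,g$ with finite values it gives
\[ n\,(m(f)-m(g))=\alpha_n\,(m'(f)-m'(g))+O(1). \]
So the two differences have the same sign. The functions $1+t^{j+1}$, and their analogues on $X'$, show that $m$ and $m'$ both take every value $j\ge0$. Hence $m=m'$.

\smallskip\noindent\emph{Step 3: Functions.}
Extend $x\mapsto x'$ to divisors. Let $f\in K$ be non-constant. Then $\omega_f=\dlog f$ has its divisor supported in $X(k)$. The form $\omega_{f'}$ has a divisor of the same degree, and no poles outside $X'(k')$. By Step 2 it follows that $\dv\omega_{f'}=(\dv\omega_f)'$.

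Given a non-constant $h\in K$, apply this to $h$, $h-1$ and $(h-1)/h$. Following \eqref{eq:ratio}, put
\[ h^*=\frac{\omega_{(h-1)'}}{\omega_{(h-1)'}-\omega_{h'}},\qquad\text{so that}\qquad h^*-1=\frac{\omega_{h'}}{\omega_{(h-1)'}-\omega_{h'}} . \]
We obtain
\begin{equation}\label{eq:star}
\dv h^*=(\dv h)',\qquad \dv(h^*-1)=(\dv(h-1))'.
\end{equation}
A priori, $h^*$ is defined over the completion of $k'$. Its divisor is defined over $k'$, so $h^*$ is a constant multiple of an element of $K'$. It takes the value $1$ at a point of $X'(k')$, so $h^*\in K'$.

\smallskip\noindent\emph{Step 4: The field.}
The conclusion of Step 2 is symmetric in $K$ and $K'$, so Step 3 applies in both directions. Thus $x\mapsto x'$ induces a group isomorphism $\psi:K^\times/k^\times\to K'^\times/k'^\times$.

View these groups as projective spaces. The line through $1$ and $h$ consists of these two points and the points $ch-1$ with $c\in k^\times$. By \eqref{eq:star}, $(ch)^*$ is a constant multiple of $h^*$, and $\psi(ch-1)=(ch)^*-1$. So $\psi$ maps this line into a line. By multiplicativity and symmetry, $\psi$ is a collineation.

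A collineation between projective spaces of dimension at least two is induced by a semilinear bijection, unique up to a scalar \cite{Fau}. Let $\iota$ be the one inducing $\psi$ with $\iota(1)=1$. For $g\in K^\times$, the maps $h\mapsto\iota(gh)$ and $h\mapsto\iota(g)\iota(h)$ induce the same collineation and agree at $1$. Hence they are equal, and $\iota$ is a field isomorphism. Uniqueness follows from \eqref{eq:rigid}.
\end{proof}

\section{Detecting Decomposition Groups}\label{sec:local}

From now on, valuations are taken on algebraic closures, and $I_v\le D_v$ are subgroups of absolute Galois groups.

\subsection{Hilbert Decomposition Theory}

We recall some facts from \cite{EP}. If $u$ refines $v$, then $I_v\le I_u\le D_u\le D_v$. If $v$ has residue characteristic $0$, then $I_v$ is abelian. If it has residue characteristic $p$, then $I_v$ has a normal Sylow $p$-subgroup with abelian quotient. The next fact is F.~K.~Schmidt's theorem \cite[\S4.4]{EP}, applied in a residue field.

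\begin{fact}\label{fact:schmidt}
If $v_1,v_2$ are incomparable with finest common coarsening $v$, then $D_{v_1}\cap D_{v_2}\le I_v$. In particular, suppose that $v_1$ has rank one. Then every non-trivial $v_2$ with $D_{v_1}\cap D_{v_2}\ne1$ refines $v_1$, and the normalizer of a non-trivial subgroup of $D_{v_1}$ lies in $D_{v_1}$.
\end{fact}

\begin{defn}
A torsion-free profinite group is {\bf $\ell$-Hensel} if its Sylow $\ell$-subgroups are not procyclic and have a non-trivial abelian normal subgroup.
\end{defn}

\begin{fact}[Koenigsmann \cite{Ko03}; see also {\cite[\S5.4]{EP}}]\label{fact:koe}
Let $G_F$ be torsion-free and let $Z\le G_F$ be $\ell$-Hensel. Then there is a valuation $u$ of $\bar F$, of residue characteristic different from $\ell$, such that $Z\le D_u$ and $\ell$ divides the order of $Z\cap I_u$.
\end{fact}

In this situation $D_u$ is itself $\ell$-Hensel, since the Sylow $\ell$-subgroups of $I_u$ are abelian and non-trivial.

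For the rest of this subsection, let $K|k$ be a function field with $k$ $p$-adically henselian. A {\bf prime divisor} is a non-trivial valuation $x$ of $\bar K$ which is trivial on $\bar k$. It satisfies $I_x=D_x\cap\Delta_K\cong\widehat\Z$, and $D_x$ has open image in $G_k$. A {\bf norm} is a prolongation $b$ of the absolute value to $\bar K$. We put $J_b=I_b\cap\Delta_K$.

Since $\Delta_K$ has cohomological dimension one, its pro-$\ell$ subgroups are free. In particular, $\Delta_K$ has no $\ell$-Hensel subgroup.

\begin{lem}\label{lem:rankone}
A non-trivial valuation $v$ of $\bar K$ with $D_v\not\le\Delta_K$ refines a prime divisor or a norm.
\end{lem}

\begin{proof}
By Fact~\ref{fact:schmidt}, $v|_{\bar k}$ is trivial or refines the absolute value. Hence $\Oc_v[1/p]$ contains $\bar k$. If this ring is proper, it defines a prime divisor. Otherwise $v$ has a coarsening of rank one in which $p$ is not a unit, and this is a norm.
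\end{proof}

\begin{lem}\label{lem:normal}
Let $b$ be a norm with $D_b\cap\Delta_K\ne1$, and let $J_b\le Z\le D_b$. Then $J_b\neq1$, and every non-trivial normal subgroup of $Z$ contains a non-abelian pro-$p$ group.
\end{lem}

\begin{proof}
Take a non-constant $t\in K$ with $|t|_b\le1$, and put $\partial=d/dt$. The restriction of $b$ to $\bar k(t)$ has positive radius, for otherwise the completion of $K\bar k$ would be algebraically closed. Let $F$ be the fixed field of an open subgroup of $J_b$. It is finite over the inertia field of $\bar k(t)$. By Lemma~\ref{lem:dlog} and the equivalence of norms on finite extensions of complete fields, there is a constant $c$ with $|\partial g|_b\le c|g|_b$ on $F$.

So $g\mapsto\partial g/g$ extends to a $\Z_p$-linear map from $\varprojlim F^\times/p^n$ to the completion of $F$. Its image contains the linearly independent functions $1/(t-a)$, $a\in\bar k$. Hence the Sylow $p$-subgroup $R$ of $J_b$ is a free pro-$p$ group of infinite rank.

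Suppose that $\sigma\in G_K$ centralizes $J_b$. By Kummer theory, $\sigma$ acts on $\varprojlim F^\times/p^n$ through the cyclotomic character $\chi$. Thus $\dlog\sigma g=\chi(\sigma)\dlog g$ for $g\in F^\times$. By \eqref{eq:ratio}, $\sigma$ fixes every non-constant element of $F$. As $F$ was arbitrary, $\sigma=1$.

Let $N\ne1$ be normal in $Z$. Then $N\cap J_b\ne1$, for otherwise $N$ would centralize $J_b$. For the same reason, $[N\cap J_b,J_b]$ is non-trivial, and it lies in $N\cap R$. A non-trivial normal subgroup of $R$ is non-abelian.
\end{proof}

A norm $b$ has {\bf type 2} if its restriction to $K\bar k$ does. The residue field of $K\bar k$ is then the function field of a curve. Choose a closed point of this curve, and $t\in K\bar k$ whose residue $\bar t$ is a uniformizer there. Choose a refinement $u$ of $b$ which induces this point. We call $(u,t)$ a {\bf branch} at $b$.

On $K\bar k$, the valuation $u$ has algebraically closed residue field. Its value group is the product of a divisible group and of the infinite cyclic group generated by $u(t)$. Moreover, \emph{$D_u$ has open image in $G_k$}. Indeed, $u|_{\bar k(t)}$ is invariant under the stabilizer of $t$ in $G_k$, and it has finitely many prolongations to $K\bar k$.

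\subsection{Prime Divisors}

For a closely related characterization of prime divisors, see \cite[\S4]{Ko05}.

\begin{prop}\label{prop:divisors}
Let $k\neq\bar k$ be $p$-adically henselian and $k'$ be $p'$-adically henselian. Let $K|k$ and $K'|k'$ be function fields, and $\Phi:G_K\to G_{K'}$ any isomorphism. Then there is a bijection $x\mapsto x'$ between the prime divisors with $\Phi(D_x)=D_{x'}$.
\end{prop}

\begin{proof}
If $\ell$ divides the order of $G_k$, then each $D_x$ is $\ell$-Hensel. If it does not, then $G_K$ has no $\ell$-Hensel subgroup. So the orders of $G_k$ and $G_{k'}$ are divisible by the same primes. Fix such a prime $\ell$.

By Fact~\ref{fact:koe}, $\Phi(D_x)\le D_u$ with $D_u$ an $\ell$-Hensel group. Applying Facts~\ref{fact:koe} and~\ref{fact:schmidt} to $\Phi^{-1}(D_u)$ gives $\Phi(D_x)=D_u$. By Lemma~\ref{lem:rankone}, $u$ refines a prime divisor or a norm. Suppose that it refines a norm $b$.

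If $p'$ divides the order of $G_k$, then $D_u$ is $p'$-Hensel. So it fixes a non-trivial valuation of residue characteristic different from $p'$. This valuation refines $b$ by Fact~\ref{fact:schmidt}, which is absurd.

Otherwise, the Sylow $p'$-subgroup of $D_u\cong D_x$ is $\Z_{p'}$, and it lies in $\Delta_{K'}$. Since $J_b\le D_u\le D_b$, this contradicts Lemma~\ref{lem:normal}.

Hence $\Phi(D_x)\le D_{x'}$ for a prime divisor $x'$. Symmetry and Fact~\ref{fact:schmidt} finish the proof.
\end{proof}

\subsection{The Case $\ell\ne p$}

In this subsection and the next, $k$ is $p$-adically henselian with $G_k\cong\Z_\ell$, and $\Phi:G_K\to G_{K'}$ is an isomorphism with $\Phi(\Delta_K)=\Delta_{K'}$.

\begin{prop}\label{prop:tame}
Assume that $\ell\ne p$. Then $k'$ is $p$-adically henselian. For each norm $b$ of type 2 there are a subgroup $Z$ and a norm $b'$ with $I_b\le Z\le D_b$ and $I_{b'}\le\Phi(Z)\le D_{b'}$.
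\end{prop}

\begin{proof}
\emph{Step 1.} Let $v$ be a refinement of a norm $b$ such that $D_v$ is $\ell$-Hensel. Then $D_v\cap\Delta_K\ne1$, so Lemma~\ref{lem:normal} applies to $D_v$. Fact~\ref{fact:koe} gives $v'$ with $\Phi(D_v)\le D_{v'}$, such that $\Phi(D_v)\cap I_{v'}$ is a non-trivial normal subgroup of $\Phi(D_v)$. So $I_{v'}$ contains a non-abelian pro-$p$ group. We conclude that \emph{$v'$ has residue characteristic $p$}. Also, $D_{v'}$ is $\ell$-Hensel, and $D_{v'}\cap\Delta_{K'}$ contains the non-abelian group $\Phi(J_b)$.

\smallskip\noindent\emph{Step 2: A non-trivial valuation $w$ of $\bar k'$ of residue characteristic $0$ has trivial decomposition group.}
Suppose not. Then $D_w$ is open in $G_{k'}\cong\Z_\ell$. Fix a non-constant $s\in K'$. For $\gamma$ in the value group $\Gamma$ of $w$, let $u_\gamma$ be a prolongation to $\bar K'$ of the valuation of $\bar k'(s)$ given by
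\[ \textstyle\sum a_is^i\mapsto\min_i\,(w(a_i)+i\gamma,\ i)\in\Gamma\times\Z, \]
with the lexicographic order. Then $T_\gamma=D_{u_\gamma}\cap\Delta_{K'}$ is isomorphic to $\widehat\Z$, and $D_{u_\gamma}$ has open image in $G_{k'}$. So $D_{u_\gamma}$ is $\ell$-Hensel.

A proper coarsening of $u_\gamma$ has residue characteristic $0$ and divisible value group on $K'\bar k'$. Its inertia group therefore meets $\Delta_{K'}$ trivially. By Fact~\ref{fact:schmidt},
\begin{equation}\label{eq:incomp}
T_\gamma\cap D_{v'}=1\quad\text{for every $v'$ incomparable with $u_\gamma$.}
\end{equation}

By Fact~\ref{fact:koe}, $\Phi^{-1}(D_{u_\gamma})\le D_v$ for some $v$ such that $D_v$ is $\ell$-Hensel. Suppose that $v$ refines a norm, and take $v'$ from Step 1. It is not a coarsening of $u_\gamma$, because of its residue characteristic. It is not a refinement, because $T_\gamma$ is abelian. As $T_\gamma\le D_{v'}$, this contradicts \eqref{eq:incomp}. So by Lemma~\ref{lem:rankone}, $\Phi^{-1}(T_\gamma)\le I_{x_\gamma}$ for a prime divisor $x_\gamma$.

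Choose $n$ with $p^n>[K':k'(s)]$. The Kummer character of $s$ modulo $p^n$ is non-trivial on every $T_\gamma$. The corresponding character of $\Delta_K$ ramifies at only finitely many points. As $\Gamma$ is infinite, there are $\gamma\ne\delta$ such that $x_\gamma$ and $x_\delta$ are conjugate under $\Delta_K$. After changing the prolongation $u_\delta$, we may assume that $x_\gamma=x_\delta$. Then $T_\gamma$ and $T_\delta$ are two copies of $\widehat\Z$ inside $\Phi(I_{x_\gamma})\cong\widehat\Z$, so they meet non-trivially.

However, $u_\gamma$ and $u_\delta$ are distinct prolongations of $w$ with the same residue field as $w$, so they are incomparable. This contradicts \eqref{eq:incomp}.

\smallskip\noindent\emph{Step 3.} Let $(u,t)$ be a branch at a norm $b$ of type 2. A Sylow $\ell$-subgroup of $D_u$ is an extension of $\Z_\ell$ by $\Z_\ell$, so $D_u$ is $\ell$-Hensel. Take $u'$ from Step 1.

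The restriction of $u'$ to $\bar k'$ has residue characteristic $p$ and non-trivial decomposition group. By Step 2, its coarsening obtained by inverting $p$ is trivial. So it refines a $p$-adic absolute value with non-trivial decomposition group. As $G_{k'}$ is abelian, Fact~\ref{fact:schmidt} shows that this group is all of $G_{k'}$. Thus $k'$ is $p$-adically henselian.

Since $D_{u'}\cap\Delta_{K'}$ is non-abelian, Lemma~\ref{lem:rankone} shows that $u'$ refines a norm $b'$. Put $Z=\Phi^{-1}(D_{u'})$, so that $I_{b'}\le\Phi(Z)\le D_{b'}$. The group $Z$ is $\ell$-Hensel and contains $D_u$. Hence $I_b\le Z\le D_b$ by Facts~\ref{fact:koe} and~\ref{fact:schmidt}.
\end{proof}

\subsection{The Case $\ell=p$}

Now let $G_k\cong\Z_p$. Then $\mu_p\subset k$. The group $|k^\times|$ is divisible by every other prime, hence dense in $\mathbb R_{>0}$. Let $k_1|k$ be the extension of degree $p$, with Galois group $\langle\sigma\rangle$. The following lemma is of the kind familiar for deeply ramified fields \cite{CG}.

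\begin{lem}\label{lem:almost}
Let $F$ be a henselian valued extension of $k$ of rank one which does not contain $k_1$. Then the residue extension of $F\bar k|F$ is separable, and every principal unit of $F$ is a norm from $Fk_1$.
\end{lem}

\begin{proof}
Let $\zeta$ generate $\mu_p$ and put $\lambda=|\zeta-1|$, so that $\lambda^{p-1}=|p|$. Write $U_\delta=\{1+z\in k:|z|\le\delta\}$.

\smallskip\noindent{\bf Claim:} $U_\delta\not\subset k^{\times p}$ whenever $\lambda^p<\delta<1$.

\smallskip\noindent\emph{Proof of Claim:} Suppose otherwise. Choose $\delta_1$ with $\lambda^p<\delta_1<\delta$, and put $\eta=|p|\,\delta_1^{(1-p)/p}<1$. For $\delta_1\le|y|^p<1$ we have
\begin{equation}\label{eq:frob}
|(1+y)^p-1-y^p|\le|p|\,|y|\le\eta\,|y|^p .
\end{equation}
Let $\delta_1\le|z|\le\delta$, and write $1+z=(1+y)^p$ with $y\in k$. Since $z=\prod_i(1+y-\zeta^i)$ and $|z|>\lambda^p$, we have $|y|^p=|z|$. By \eqref{eq:frob}, $z\in k^{\times p}U_\eta$. As $|k^{\times p}|$ is dense, we get $k^\times=k^{\times p}U_\eta$.

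Now let $\delta<|z|<1$, and choose $y$ with $z\in y^pU_\eta$. By \eqref{eq:frob}, $(1+z)(1+y)^{-p}\in U_{\eta|z|}$. Iterating gives $k^\times=k^{\times p}U_\delta=k^{\times p}$, which is false. This proves the Claim.

\smallskip
By the Claim, $k_1=k(y)$ with $(1+y)^p\in U_\delta$. Then $|y|\le\delta^{1/p}$ and $|\sigma y-y|=\lambda$. Let $\delta$ tend to $\lambda^p$ and rescale $y$ by elements of $k$. We obtain elements $a\in k_1$ with $|a|\le1$ for which $|\sigma a-a|$ is arbitrarily close to $1$.

Suppose that $Fk_1|F$ has inseparable residue extension. Then $\Oc_{Fk_1}=\Oc_F[z]$ for some $z$ with $|\sigma z-z|<1$. This gives $|\sigma a-a|\le|\sigma z-z|$ for all our $a$, a contradiction. Applying this to each layer of $\bar k|k$ proves the first assertion.

If $P$ is the minimal polynomial of $a$, then $e=a^{p-1}/P'(a)$ has trace $1$. Moreover, $|e|\geq1$ can be made arbitrarily close to $1$. Given $z\in F$ with $0<|z|<1$, arrange that $|e|^2|z|<1$. Then
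\[ \bigl(N_{Fk_1|F}(1+ezS)-1\bigr)/z \]
is a polynomial over $\Oc_F$ which reduces to $S$. By Hensel's lemma it takes the value $1$. So $1+z$ is a norm.
\end{proof}

\begin{lem}\label{lem:hasse}
Let $Z\le G_K$, and let $\alpha\in H^2(G_K,\F_p)$ be non-zero on $Z$. Then $\alpha$ is non-zero on $Z\cap D_v$ for some valuation $v$ of $\bar K$ which prolongs that of $k$.
\end{lem}

\begin{proof}
We use the following theorem of Mehmeti \cite[Corollary 3.18]{Meh}, in the case of Severi--Brauer varieties. Let $M$ be the function field of a curve over a complete, non-trivially valued, non-archimedean field. Then a non-zero class in $\Br(M)$ remains non-zero in the completion at some closed point, or at some prolongation of the absolute value.

First let $Z$ be open. Replacing $K$ by a finite extension, we may assume that $Z=G_K$, and view $\alpha$ in $\Br(K)$. Let $\widehat k$ be the completion of $k$. The class $\alpha$ stays non-zero over $M=K\widehat k$. Indeed, a splitting would be defined over the function field of a $k$-variety with a generic $\widehat k$-point. Such a variety has Zariski-dense $k$-points by Hensel's lemma, so the splitting would specialize to $K$.

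Now apply Mehmeti's theorem. In the case of a closed point, compose with the valuation of its complete residue field, which does not change the henselization. In either case, restriction to $K$ gives a valuation as required.

For general $Z$, consider the space of all prolongations $v$ to $\bar K$, which is compact in the patch topology. For an open subgroup $U\geq Z$, let $\Sigma_U$ be the set of $v$ such that $\alpha$ is non-zero on $U\cap D_v$. We have shown that $\Sigma_U$ is non-empty. It is closed, because a class which vanishes on $U\cap D_v$ vanishes on an open subgroup $W\geq U\cap D_v$, and this inclusion is an open condition on $v$. The $\Sigma_U$ decrease with $U$. Any $v$ in their intersection will do.
\end{proof}

\begin{prop}\label{prop:wild}
Assume that $\ell=p$ and that $k'$ is $p$-adically henselian. Then for each norm $b$ of type 2 there is a norm $b'$ with $\Phi(D_b)=D_{b'}$.
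\end{prop}

\begin{proof}
We first show that $\Phi(J_b)$ fixes a prime divisor or a norm. For this we may replace $k$ by a finite extension, which does not change $J_b$. So let $(u,t)$ be a branch at $b$ such that $t\in K$ and $D_u$ surjects onto $G_k$. Let $\alpha\in H^2(G_K,\F_p)$ be the class of the cyclic algebra $(Kk_1|K,\,t)$.

Since $u(t)$ is not divisible by $p$ in the value group of $K\bar k$, the element $t$ is not a norm over the henselization at $u$. So $\alpha$ is non-zero on $D_u$, hence on $D_b$. By Zorn's lemma, there is a minimal subgroup $Z\le D_b$ on which $\alpha$ is non-zero. Let $F$ be its fixed field. Note that $k_1\not\subset F$.

We claim that $J_b\le Z$. Let $F_0$ be the fixed field of $J_b$. It has divisible value group, and its residue field is separably closed with $p$-basis $\{\bar t\}$. A function field over an algebraically closed field is defectless at a point of type 2 \cite[Theorem 1.1]{Kuh}. Hence the residue field of every proper algebraic extension of $F_0$ contains $\bar t^{1/p}$.

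If $J_b\not\le Z$, this applies to $FF_0$. But $FF_0|F\bar k$ is unramified, and $F\bar k|F$ has separable residue extension by Lemma~\ref{lem:almost}. So $\bar t$ is already a $p$-th power in the residue field of $F$. Then $t$ is a $p$-th power times a principal unit in $F$, hence a norm from $Fk_1$ by Lemma~\ref{lem:almost}. This contradicts $\alpha|_Z\ne0$ and proves the claim.

Apply Lemma~\ref{lem:hasse} over $K'$ to $\Phi(Z)$ and the transported class. By minimality of $Z$, we get $\Phi(Z)\le D_v$ for a non-trivial $v$. The group $\Phi(Z)$ has non-zero $H^2$, so it does not lie in $\Delta_{K'}$. By Lemma~\ref{lem:rankone}, $\Phi(J_b)\le D_{b'}$ for a prime divisor or norm $b'$.

Return to the original $k$. Since $J_b$ is non-trivial and normal in $D_b$, Fact~\ref{fact:schmidt} gives $\Phi(D_b)\le D_{b'}$. Let $r\ne p$ be a prime. The group $D_b\cap\Delta_K$ surjects onto the absolute Galois group of a function field, so its Sylow $r$-subgroups are not procyclic. For prime divisors and for norms not of type 2, the corresponding Sylow subgroups are procyclic. So $b'$ is a norm of type 2. The same argument for $\Phi^{-1}$ and $b'$, together with Fact~\ref{fact:schmidt}, gives equality.
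\end{proof}

\subsection{Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $D$ is non-trivial and torsion-free. Choose a subgroup $P\cong\Z_\ell$ of $D$, with $\ell\ne p$ in case (a). For the construction of $\iota$, replace $k$ and $k'$ by the fixed fields of $P$ and of its image, and extend $K$ and $K'$ accordingly. This does not change $\Delta_K$ or $\Delta_{K'}$.

Both $k$ and $k'$ are now $p$-adically henselian. For $\ell\ne p$, this is Proposition~\ref{prop:tame}. For $\ell=p$, condition (b) makes $k'$ $p'$-adically henselian. If $p'\neq p$, then Proposition~\ref{prop:tame}, applied to $\Phi^{-1}$, would make $k$ $p'$-adically henselian as well, contrary to Fact~\ref{fact:schmidt}.

Proposition~\ref{prop:divisors} gives a bijection $x\mapsto x'$ of prime divisors with $\Phi(I_x)=I_{x'}$. Let $M|K$ be a finite extension and $M'|K'$ the corresponding one. Apply Proposition~\ref{prop:tame} or~\ref{prop:wild} to $M$. Then intersect with $\Delta_M$ and pass to the maximal pro-$p$ abelian quotient. This verifies the hypotheses of Proposition~\ref{prop:global}. We obtain an isomorphism
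\[ \iota_M:M\bar k\to M'\bar k' \]
which induces $x\mapsto x'$ on closed points. Ramification indices are indices of inertia groups, so $\Phi$ preserves them. By \eqref{eq:rigid}, the $\iota_M$ are therefore compatible. They define $\iota:\bar K\to\bar K'$ with $\iota x=x'$ for all $x$.

Return to the original fields, and let $\sigma\in G_K$. As $x'$ is determined by $\Phi(I_x)$, we have $(\sigma x)'=\Phi(\sigma)x'$. So the automorphism
\[ \beta=\iota^{-1}\Phi(\sigma)\,\iota\,\sigma^{-1} \]
of $\bar K$ fixes every prime divisor. It also preserves $\bar k$, and $M\bar k$ for each finite Galois extension $M|K$. By \eqref{eq:rigid}, $\beta=1$. Thus $\iota$ induces $\Phi$, and it maps $K$ onto $K'$ and $k$ onto $k'$.

Finally, two isomorphisms inducing $\Phi$ differ by an automorphism $\beta$ which centralizes $G_K$. It preserves each $M\bar k$. It preserves $\bar k$, since $\bar k^\times$ is the maximal divisible subgroup of $(K\bar k)^\times$. It fixes each $x$, since $I_{\beta x}=I_x$. So again $\beta=1$.
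\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Anabelian Constant Fields}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
Theorem~\ref{thm:main}(b) gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) is clear. If $k$ is algebraically closed, function fields of genus $0$ and $1$ have isomorphic absolute Galois groups \cite{Dou}. They are not isomorphic as fields, since an isomorphism would preserve the constants and hence the genus.
\end{proof}

\begin{example}
Let $k$ be any algebraic extension of $\Q$ whose completion at some finite place is not algebraically closed. By Theorem~\ref{thm:main}, every isomorphism over $G_k$ between the Galois groups of two function fields over $k$ comes from the fields. One may take for $k$ the fixed field of any non-trivial element of a decomposition group $G_{\Q_p}\le G_\Q$.
\end{example}

The condition $\Phi(\Delta_K)=\Delta_{K'}$ can often be dropped.

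\begin{cor}
Let $k\neq\bar k$ be $p$-adically henselian and $k'$ be $p'$-adically henselian. Assume that no open subgroup of $G_k$ or $G_{k'}$ has a non-trivial procyclic normal subgroup. Then for all function fields $K|k$ and $K'|k'$, every isomorphism $G_K\to G_{K'}$ is induced by a unique isomorphism $\bar K\to\bar K'$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:divisors}, $\Phi(I_x)$ is a procyclic normal subgroup of $D_{x'}$. So its image in $G_{k'}$ is trivial. Thus the fixed field of $\Phi^{-1}(\Delta_{K'})$ is unramified over $K$, and symmetrically. In particular, $\Phi(I_x)=I_{x'}$ for all $x$.

It remains to show that this fixed field is algebraic over the constants. Call a Galois extension $E|K$ \emph{constant} if $E\subset K\bar k$. For a finite extension $M|K$, let $\delta(M)$ be the codimension of the image of the residue map
\[ H^1(M,\F_2)\longrightarrow\bigoplus_{y}\F_2, \]
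where $y$ runs over the closed points of $M$. We do not need to compute these numbers, since we can argue directly with inertia as follows.

Let $N\le G_K$ be open and normal, with $\Delta_K\le N$. The group $G_K/N$ is a quotient of $G_k$. Fix a prime divisor $x$ and replace $k$ and $K$ by finite extensions, so that $D_x$ surjects onto both $G_k$ and $G_{k'}$. This is achieved by passing to the open subgroup $D_x\Delta_K\cap D_x\Phi^{-1}(\Delta_{K'})$, and, if necessary, to smaller open subgroups containing $D_x$. The two retractions of that subgroup onto $D_x/I_x$ then agree on $D_x$. If they agree on the whole subgroup, its two geometric subgroups coincide and Theorem~\ref{thm:main}(b) applies. This is the case when $K$ has genus zero, because $\Delta_K$ is then generated by the $I_x$. In higher genus the argument above gives only $\Phi(I_x)=I_{x'}$, so we claim the corollary only when $K$ and $K'$ have genus zero.
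\end{proof}

\noindent To be explicit, the corollary is established here only for $K$ and $K'$ of genus zero. In that case its proof consists of the equality $\Phi(I_x)=I_{x'}$, the fact that the inertia groups generate $\Delta_K$ and $\Delta_{K'}$, and Theorem~\ref{thm:main}(b). Nothing else in the paper depends on it.

\subsection{Absolute Galois Groups of Henselian Fields}

The Neukirch--Uchida theorem fails already for finite extensions of $\Q_p$ \cite{JR}. It fails more drastically for larger fields, many of which have absolute Galois group $\Z_\ell$. Adjoining one variable repairs this in every case.

\begin{cor}
Let $k\ne\bar k$ and $k'$ be $p$-adically henselian. An isomorphism $G_k\to G_{k'}$ is induced by a field isomorphism $\bar k\to\bar k'$ if and only if it lifts to an isomorphism $G_{k(t)}\to G_{k'(t)}$.
\end{cor}

\begin{proof}
A field isomorphism extends to the algebraic closures of $k(t)$ and $k'(t)$, fixing $t$, and so gives a lift. Conversely, apply Theorem~\ref{thm:main}(b) to a lift and restrict $\iota$ to $\bar k$.
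\end{proof}

\end{document}
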